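\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Hodge Laplacians and their hidden symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Laplacian of a generic Riemannian metric has simple spectrum on functions, but on differential forms some multiple eigenvalues survive every perturbation. We determine the generic multiplicities in all degrees, on every closed connected manifold of dimension at least three. They are caused entirely by a monoid of hidden symmetries, which contains the exterior derivative: for a generic metric, the eigenspace of each positive eigenvalue is an indecomposable representation of this monoid. This settles a problem that goes back to Millman. More generally, we prove Arnold's transversality hypothesis for the Hodge Laplacian along generic families of metrics with any number of parameters, also in the presence of a finite group of isometries. We end by listing the multiplicities that this permits.
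\end{abstract}

\section{Introduction}
The Laplace operator on differential forms occurs throughout geometry and physics. Its eigenforms describe vibrating membranes, electromagnetic modes and Beltrami flows, and its eigenvalues are the input for analytic torsion. This paper is about the multiplicities in the eigenvalue problem
\begin{align}\label{eigen}
\Delta_g\alpha:=(d\delta+\delta d)\alpha=\lambda\alpha\ \mbox{ with }\ \lambda>0\, .
\end{align}
Here $\alpha$ is a real differential form on a closed connected $n$-manifold, and the Riemannian metric $g$ is thought of as a parameter.

For functions the situation is well understood. Uhlenbeck \cite{Uhl} proved that the spectrum is generically simple. Arnold \cite{Arn} proposed that in families, multiple eigenvalues should occur with the codimensions found for symmetric matrices by von Neumann and Wigner. The transversality that this requires fails at certain metrics \cite{CdV}, but Greilhuber and Kepplinger \cite{GK} showed that these have infinite codimension. Generic irreducibility of eigenspaces under a finite group was studied by Zelditch \cite{Zel} and recently by Morozov and Shelukhin \cite{MS}.

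For forms, Millman \cite{Mil} observed in 1980 that Uhlenbeck's theorem cannot hold as stated: on an oriented manifold of even dimension, all multiplicities in the middle degree are even. This raised the problem of finding the generic multiplicities in each degree. Enciso and Peralta-Salas \cite{EP} proved generic simplicity for $n=3$, and Kepplinger \cite{Kep} treated paths of metrics in that dimension. Gier and Hislop \cite{GH} showed that for $n=5$ the eigenvalues on coexact $2$-forms are generically double. As far as we know, the problem has remained open in every dimension $n\geq4$, and Arnold's hypothesis for forms with arbitrarily many parameters was open even for $n=3$.

We state our answers in the terminology of Rink and Sanders \cite{RS}. They explain the spectral degeneracies of network dynamical systems by a monoid of \emph{hidden symmetries}, which need not be invertible. An equivariant reduction and a codimension count then show, under a condition on the representation, that a generic critical eigenspace is indecomposable. Equation (\ref{eigen}) has a noninvertible symmetry too: the nilpotent operator $d$ commutes with $\Delta_g$ for all $g$ at once. Together with the grading, the Hodge star and any prescribed finite group of isometries, it generates a monoid $\Sigma$.

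Our main result, Theorem \ref{main}, says that $\Sigma$ explains everything. For $n\geq3$, along a generic $k$-parameter family of metrics, the eigenvalues of (\ref{eigen}) unfold like those of a generic family of symmetric matrices commuting with $\Sigma$. For $k=0$ this gives the solution of Millman's problem. The positive eigenvalues on $p$-forms are generically simple, with the following exceptions, which occur only on orientable manifolds and are exactly double:
\begin{itemize}
\item[i)] for $n=2j$, the eigenvalues on $j$-forms;
\item[ii)] for $n=4j+1$, those on coexact $2j$-forms and on exact $(2j+1)$-forms.
\end{itemize}
Functions are covered by the proof, but our claim to novelty concerns forms of positive degree.

The difficulty is that a metric has only $n(n+1)/2$ components, far fewer than a quadratic form on the exterior algebra. A failure of transversality therefore yields only a weak pointwise identity between eigenforms. We strengthen it step by step, by differentiating it along rapidly oscillating variations of the metric. Several ingredients have precedents. The strategy of confining the failure of transversality to a set of infinite codimension is that of \cite{GK}. The study of the vanishing order of a kernel on the diagonal is related to the treatment of Petri's condition by Wendl \cite{Wen} and by Doan and Walpuski \cite{DW}. That oscillations produce new effective coefficients is familiar from small amplitude homogenization \cite{Tar}.

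We proceed as follows. Section \ref{sechodge} fixes notation and recalls how $\Delta_g$ varies with $g$. In Section \ref{sechidden} we describe the hidden symmetries and their representations, and in Section \ref{secreduction} we reduce (\ref{eigen}) to a finite dimensional equivariant problem. Section \ref{secosc} computes the effect of an oscillating variation. The main theorem is stated and proved in Section \ref{secgeneric}, and Section \ref{seclist} turns it into a list of multiplicities.

\section{Hodge Laplacians}\label{sechodge}
Throughout, $M$ is a closed connected oriented manifold of dimension $n\geq3$, and $G$ is a finite group acting smoothly and effectively on $M$. The group may be trivial. We write $\chi(\gamma)=\pm1$ according as $\gamma\in G$ preserves or reverses the orientation. Nonorientable manifolds will be treated in Section \ref{seclist} through their orientation covers. We fix a coordinate ball $U\subset M$ whose translates under $G$ are pairwise disjoint. It exists because a nontrivial isometry of a connected manifold has a nowhere dense fixed point set.

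Let $\M$ be the set of smooth $G$-invariant metrics with the $C^\infty$-topology. It is open in a separable Fr\'echet space. A map on such a set is called smooth if its iterated directional derivatives exist and are jointly continuous. We write $\Omega=\bigoplus_p\Omega^p$ for the smooth real forms and $\langle\cdot,\cdot\rangle$ for the $L^2$-product of $g$. Vectors and covectors are identified by means of $g$, and $\iota_\eta$ denotes contraction with $\eta$.

A variation of $g$ will be written as $\dot g=2g(h\,\cdot,\cdot)$, where $h$ is a field of symmetric endomorphisms. In an orthonormal frame, we define operators on the exterior algebra by
$$h^\wedge:=\sum_{a,b}h_{ab}\,e_a\wedge\iota_{e_b}\ \mbox{ and }\ \hat h:=\tr h-2h^\wedge\, .$$
For real $\eta\neq0$ we also set
$$\eps_\eta:=1-2|\eta|^{-2}\,\eta\wedge\iota_\eta\, .$$
This is the operator induced on forms by the reflection in $\eta^\perp$. Note that $\hat h=\eps_\eta$ when $h=\eta\otimes\eta$ and $|\eta|=1$.

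\begin{lemma}\label{variation}
We have $\dot\delta=\delta\hat h-\hat h\delta$ and $\dot\Delta=d\dot\delta+\dot\delta d$. If $\delta u=0$ and $\delta du=\lambda u$, then
$$\langle\dot\Delta u,u\rangle=\langle\hat h\,du,du\rangle-\lambda\langle\hat hu,u\rangle\, .$$
\end{lemma}
\begin{proof}
The volume form varies by the factor $\tr h$ and the inner product on covectors by $-2h$. For fixed forms, the derivative of $\langle\alpha,\beta\rangle$ is therefore $\langle\alpha,\hat h\beta\rangle$. Differentiating $\langle d\alpha,\beta\rangle=\langle\alpha,\delta\beta\rangle$ gives the formula for $\dot\delta$. The others follow, because $d$ does not depend on $g$.
\end{proof}

Besides standard elliptic theory and the theorems of Sard and Baire, we use one result without proof. It is Aronszajn's unique continuation theorem \cite{Aro}, which applies to second order elliptic systems with real scalar principal part.

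\begin{theorem}\label{ucp}
If $\Delta_g\alpha=\lambda\alpha$ on $M$ and $\alpha$ vanishes to infinite order at a point, then $\alpha=0$.
\end{theorem}

\begin{example}\label{running}
As a running example, take the flat torus $M=\R^4/(2\pi\mathbb{Z})^4$ with $G$ trivial and $\lambda=1$. The eigenspace is spanned by the products of $\cos x_a$ and $\sin x_a$ with constant forms, and has dimension $8\cdot16=128$. Consider
$$u_1=\cos x_1,\quad u_2=\sin x_1,\quad u_3=\cos x_1\,dx_2,\quad u_4=\sin x_1\,dx_2\, .$$
By Lemma \ref{variation}, for every variation of the metric,
$$\sum_{i=1,2}\langle\dot\Delta u_i,u_i\rangle=-2\int_Mh_{11}=\sum_{i=3,4}\langle\dot\Delta u_i,u_i\rangle\, .$$
So the eigenvalues in degrees $0$ and $1$ cannot be moved independently to first order.
\end{example}

\section{Hidden symmetry}\label{sechidden}
We now collect the operators that force eigenvalues to be multiple.

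\begin{definition}
The \emph{monoid of hidden symmetries} $\Sigma$ is the monoid of linear maps on $\Omega$ generated by $G$, the projections $\Omega\to\Omega^p$, the exterior derivative $d$ and the Hodge star $*$.
\end{definition}

All elements of $\Sigma$ commute with $\Delta_g$, and $*$ is the only generator that depends on $g$. Thus, for $\lambda>0$, the eigenspace $E=E(g,\lambda)\subset\Omega$ is a representation of $\Sigma$. The Hodge decomposition splits it orthogonally as
$$E=\bigoplus_{p=0}^{n-1}(E_p\oplus dE_p),\ \mbox{ where }\ E_p:=\{u\in\Omega^p\,|\,\delta u=0,\ \delta du=\lambda u\}\, .$$
The maps $\lambda^{-1/2}d:E_p\to dE_p$ and $J:=\lambda^{-1/2}{*}d:E_p\to E_{n-1-p}$ are isometric isomorphisms. Since $\delta=(-1)^{n(q+1)+1}{*}d{*}$ on $\Omega^q$, we have $J^2=\pm1$ on each $E_p$. Hence $E$ can be reconstructed from the \emph{reduced eigenspace}
$$E^\flat:=E_0\oplus\ldots\oplus E_m,\ \mbox{ where }\ m:=\lfloor(n-1)/2\rfloor\, .$$
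If $n=2m+1$, then $J$ maps $E_m$ to itself, and there
\begin{align}\label{relations}
J^2=(-1)^{m+1}\ \mbox{ and }\ \gamma J=\chi(\gamma)J\gamma\ \mbox{ for }\gamma\in G\, .
\end{align}
In this case we let $\Gamma_m=\{\pm1,\pm J\}\rtimes G$ be the abstract finite group given by (\ref{relations}). For $2p<n-1$ we put $\Gamma_p=G$. The groups $\Gamma_p$ do not depend on $g$, and $\Gamma_p$ acts orthogonally on $E_p$.

\begin{proposition}\label{endos}
Restriction to $E^\flat$ identifies the endomorphisms of $E$ that commute with $\Sigma$ with the tuples $(S_0,\ldots,S_m)$ of $\Gamma_p$-equivariant endomorphisms $S_p$ of $E_p$. This identification respects adjoints.
\end{proposition}
\begin{proof}
An endomorphism that commutes with $\Sigma$ commutes with $\delta$ and $J$. It therefore preserves each $E_p$, is $\Gamma_p$-equivariant for $p\leq m$, and is determined by its restriction to $E^\flat$.

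Conversely, extend a given tuple by $JS_pJ^{-1}$ on $E_{n-1-p}$, and then by $S(du)=d(Su)$. The extension commutes with $d$, $J$, $G$ and the projections. As ${*}du=\lambda^{1/2}Ju$, it commutes with $*$ on each $dE_p$. The same then holds on ${*}dE_p=E_{n-1-p}$, because ${*}{*}=\pm1$ in each degree. Adjoints are respected because the extension was made by isometries.
\end{proof}

We write $\Sym(E^\flat)$ for the space of self-adjoint tuples. The linear span of $\Sigma$ is closed under adjoints, so $E$ is an orthogonal sum of irreducible representations. Suppose that the nonisomorphic ones occur with multiplicities $\mu_i$. Let $\kappa_i=1,2$ or $4$ according as the $i$-th is of real, complex or quaternionic type. Counting Hermitian matrices gives
\begin{align}\label{count}
\dim\Sym(E^\flat)=\sum_i\Big(\mu_i+\kappa_i\frac{\mu_i(\mu_i-1)}{2}\Big)\, .
\end{align}
In particular, $E$ is indecomposable precisely when $\dim\Sym(E^\flat)=1$.

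\begin{remark}\label{nilpotent}
The submonoid $\{1,d,0\}$ is the three-element monoid called $\Sigma_1$ in \cite[Section 7.2]{RS}. For $0\neq u\in E_p$, the plane spanned by $u$ and $du$ is an indecomposable but reducible representation of it. The same representation causes the double eigenvalue of the three-cell feed-forward network.
\end{remark}

\begin{example}
In Example \ref{running} we have $m=1$, $\dim E_0=8$ and $\dim E_1=24$. Hence $\dim\Sym(E^\flat)=36+300$.
\end{example}

\section{Equivariant reduction}\label{secreduction}
In this section we replace $\Delta_g$ by a matrix that inherits its hidden symmetry. This plays the role of the equivariant Lyapunov-Schmidt reduction in \cite{RS}. We use spectral projections, because both $*$ and the inner product vary with $g$.

Let $\lambda_0>0$ be an eigenvalue of $\Delta_{g_0}$. Choose a bounded open interval $\mathcal{I}\ni\lambda_0$ whose closure lies in $(0,\infty)$ and contains no other eigenvalue. Put
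$$F(g):=\bigoplus_{\lambda\in\mathcal{I}}E^\flat(g,\lambda)\ \mbox{ and }\ F:=F(g_0)\, .$$

\begin{lemma}[Equivariant reduction]\label{reduction}
On a neighbourhood $\mathcal{U}\subset\M$ of $g_0$ there is a smooth family of linear maps $\Phi_g:F\to\Omega$, such that $\Phi_g$ is a degree preserving isometry onto $F(g)$ and is $\Gamma_p$-equivariant in degree $p$. Consequently,
$$r(g):=\Phi_g^{-1}\Delta_g\Phi_g$$
defines a smooth map $r:\mathcal{U}\to\Sym(F)$, and $\Phi_g\ker(r(g)-\lambda)=E^\flat(g,\lambda)$ for $\lambda\in\mathcal{I}$.
\end{lemma}
\begin{proof}
Let $\Pi_g$ be the spectral projection of $\Delta_g$ for $\mathcal{I}$. The operators $\Pi_g$, $\Delta_g^{-1}\Pi_g$ and $\Delta_g^{-1/2}\Pi_g$ are integrals of the resolvent over a fixed circle. Near $g_0$ they therefore depend smoothly on $g$, as operators between any two Sobolev spaces. So do the projection $\delta d\Delta_g^{-1}\Pi_g$, whose image in degrees $\leq m$ is $F(g)$, and the action $\rho_g$ of $\Gamma_p$, in which $J$ acts as ${*}d\Delta_g^{-1/2}$. In particular $\dim F(g)$ is constant. In degree $p$, let
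$$\Psi_g:=\frac{1}{|\Gamma_p|}\sum_{\gamma\in\Gamma_p}\rho_g(\gamma)\,\delta d\Delta_g^{-1}\Pi_g\,\rho_{g_0}(\gamma)^{-1}\, .$$
This is an equivariant map $F\to F(g)$. It is the identity at $g_0$, and hence invertible nearby. Now take $\Phi_g:=\Psi_g(\Psi_g^*\Psi_g)^{-1/2}$.
\end{proof}

Let us record what happens under a variation of $g$. Suppose that $r(g)v=\lambda v$ and put $u=\Phi_gv$. Differentiating $\Delta_g\Phi_gv=\Phi_gr(g)v$ with $v$ fixed gives
\begin{align}\label{linearized}
(\Delta_g-\lambda)\dot u+\dot\Delta u=\Phi_g\dot rv\, .
\end{align}
This has two consequences. Pairing with $E^\flat(g,\lambda)$, we see that $\Phi_g$ identifies the compression of $\dot r$ to $\ker(r(g)-\lambda)$ with the compression of $\dot\Delta$ to $E^\flat(g,\lambda)$. Here compression means restriction followed by orthogonal projection. In particular, the compression of $\dot\Delta$ lies in $\Sym(E^\flat)$.

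Next, let $R$ be the inverse of $\Delta_g-\lambda$ on $E(g,\lambda)^\perp$, extended by zero on $E(g,\lambda)$. Then
\begin{align}\label{udot}
\dot u\equiv-R\dot\Delta u\ \mbox{ and }\ d\dot u\equiv-R\dot\Delta\,du\quad\mbox{modulo }{\rm im}\,\Pi_g\, .
\end{align}
The first formula results from applying $R$ to (\ref{linearized}). The second holds because the hidden symmetry $d$ commutes with $R$, $\dot\Delta$ and $\Pi_g$. The space ${\rm im}\,\Pi_g$ is finite dimensional and does not depend on the variation.

\section{Oscillating variations}\label{secosc}
We now evaluate (\ref{udot}) for variations of high frequency. Fix $g$ and $\lambda$. Let $h$ be a symmetric endomorphism field with compact support in $U$, and let $\xi(x)=\sum_a\xi_ax_a$ be a nonzero real linear function of the coordinates. We write $\dot\Delta_\tau$ for the variation defined by $e^{i\tau\xi(x)}h$, extended to the translates of $U$ by symmetry. Complex variations are understood by linearity. We put $D=-i\partial$, and $\zeta\cdot\zeta'$ is the complex bilinear extension of the metric.

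\begin{lemma}\label{wkb}
There are degree preserving differential operators $A_j$ on $U$, of order at most $j$, such that for every $\alpha\in\Omega$ and every $\ell$,
$$e^{-i\tau\xi(x)}R\dot\Delta_\tau\alpha=\sum_{0\leq j<\ell}\tau^{-j}A_j\alpha+\mathcal{O}(\tau^{-\ell})\ \mbox{ in }C^\infty(U)\mbox{ as }\tau\to\infty\, .$$
The part of order $j$ of $A_j$ is $\sigma_j(D)$, where $\sigma_j(\zeta)$ is the term of degree $j$ in the Taylor series at $\zeta=0$ of
\begin{align}\label{symbol}
\sigma(\zeta)=\frac{(\xi+\zeta)\wedge b+b\circ(\zeta\wedge)}{(\xi+\zeta)\cdot(\xi+\zeta)},\ \mbox{ with }\ b=\iota_{\xi+\zeta}\hat h-\hat h\iota_\zeta\, .
\end{align}
In particular, $A_0=|\xi|^{-2}\xi\wedge\iota_\xi\hat h=\frac12(1-\eps_\xi)\hat h$.
\end{lemma}
\begin{proof}
Give weight one to $\tau$ and to $D$. On $U$, the operators
$$e^{-i\tau\xi(x)}\dot\Delta_\tau\ \mbox{ and }\ e^{-i\tau\xi(x)}(\Delta_g-\lambda)e^{i\tau\xi(x)}$$
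are polynomials of weight at most two in $\tau$ and $D$. The symbols of $d$ and $\delta$ are $i\zeta\wedge$ and $-i\iota_\zeta$. By Lemma \ref{variation}, the parts of weight two are therefore the numerator and the denominator of (\ref{symbol}), with $(\xi,\zeta)$ replaced by $(\tau\xi,D)$.

In the second operator the coefficient of $\tau^2$ is $|\xi|^2>0$. So it has a formal inverse $\sum_j\tau^{-2-j}B_j$, where $B_j$ has order at most $j$. Let $\sum_j\tau^{-j}A_j$ be this inverse composed with the first operator. A derivative that falls on a coefficient lowers the weight, so the parts of top weight multiply as symbols. This gives (\ref{symbol}).

The coefficients of the $A_j$ are supported in ${\rm supp}\,h$. Truncate the series, apply it to $\alpha$ and multiply by $e^{i\tau\xi(x)}$. Do the same on each translate of $U$, and let $\beta_\tau\in\Omega$ be the sum. Given $s$ and $\ell$, we have $(\Delta_g-\lambda)\beta_\tau=\dot\Delta_\tau\alpha+\mathcal{O}(\tau^{-\ell})$ in the Sobolev space $H^s$, provided that we truncate late enough. Now apply $R$, which is bounded on $H^s$. The form $R(\Delta_g-\lambda)\beta_\tau$ differs from $\beta_\tau$ by the projection of $\beta_\tau$ to $E(g,\lambda)$. Integration by parts shows that this projection decays faster than any power of $\tau$. As $s$ and $\ell$ are arbitrary, the expansion follows.
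\end{proof}

The lemma will be used together with a simple observation.

\begin{lemma}\label{finiterank}
Let $c$ be a continuous vector valued function on $U$. Suppose that $f_\tau=e^{i\tau\xi(x)}c+o(1)$ locally uniformly, and that all $f_\tau$ lie in one finite dimensional space of continuous functions. Then $c=0$.
\end{lemma}
\begin{proof}
By the Riemann-Lebesgue lemma, $f_\tau\to0$ as distributions. In a finite dimensional space this implies that $f_\tau\to0$ locally uniformly.
\end{proof}

\section{Generic eigenspaces}\label{secgeneric}
Let $T\subset\R^k$ be the closed unit ball, where $k\geq0$. The smooth families $(g_t)_{t\in T}$ in $\M$ form a Baire space in the $C^\infty$-topology.

\begin{definition}
A family is \emph{in general position} at $(t,\lambda)\in T\times(0,\infty)$ if $\Sym(E^\flat(g_t,\lambda))$ is spanned by the identity and the compressions of $\partial_{t_1}\Delta_{g_t},\ldots,\partial_{t_k}\Delta_{g_t}$.
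\end{definition}

This is Arnold's transversality condition, imposed in all degrees at once and relative to $\Sigma$. Our main result is the following.

\begin{theorem}\label{main}
Let a finite group act smoothly and effectively on a closed connected oriented manifold of dimension at least three. For $k\geq0$ and $0<\lambda_-<\lambda_+$, the $k$-parameter families of invariant metrics that are in general position on $T\times[\lambda_-,\lambda_+]$ form an open and dense set. Hence a residual set of families is in general position on $T\times(0,\infty)$.
\end{theorem}

Here is the plan. Following \cite{CdV}, we call an eigenvalue \emph{stable} if the compressions of $\dot\Delta$, for all invariant variations, fill $\Sym(E^\flat)$. Example \ref{running} shows that unstable eigenvalues exist. We construct a chain of ever stronger identities between eigenforms, beginning with the identity that expresses instability. The set where one of them holds and the next fails has infinite codimension, and unique continuation prevents all of them from holding. A generic family therefore has only stable eigenvalues, and Sard's theorem does the rest.

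\subsection{Unstable eigenvalues}
We first make precise what is meant by infinite codimension.

\begin{definition}
Let $\mathcal{X}$ be open in a separable Fr\'echet space. A subset of $\mathcal{X}$ is \emph{thin} if, for every $\ell$, it is covered by countably many zero sets of submersions from open subsets of $\mathcal{X}$ to $\R^\ell$.
\end{definition}

Countable unions of thin sets are thin.

\begin{lemma}\label{thin}
Let $\Theta:\mathcal{X}\to C^\infty(U,\R^q)$ be smooth. The set of zeros of $\Theta$ at which its derivative has infinite rank is thin.
\end{lemma}
\begin{proof}
At such a zero, choose $\ell$ directions with linearly independent images. There are $\ell$ evaluations, each of one component at one point of $U$, that are independent on the span of these images. Composing $\Theta$ with them gives a submersion near the zero. By the Lindel\"of property, countably many such neighbourhoods suffice.
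\end{proof}

Fix a reduction as in Lemma \ref{reduction}. For $0\leq p\leq m$, let $\mathcal{X}_p$ be the set of $(g,\lambda,S)\in\mathcal{U}\times\mathcal{I}\times\Sym(F)$ with $S_0=\ldots=S_{p-1}=0$ and $S_p\neq0$. It is open in a separable Fr\'echet space. Let $Z_p\subset\mathcal{X}_p$ be defined by
$$(r(g)-\lambda)S=0\ \mbox{ and }\ \tr(S\dot r)=0\ \mbox{ for all invariant variations of }g\, .$$
If $g\in\mathcal{U}$ has an unstable eigenvalue $\lambda\in\mathcal{I}$, then $(g,\lambda,S)\in Z_p$ for some $S$ and $p$. Indeed, take a nonzero element of $\Sym(E^\flat)$ orthogonal to all compressions, transport it by $\Phi_g$ and extend it by zero. Our aim is to prove that $Z_p$ is thin.

Write $S=\sum_is_i\,v_i\otimes v_i$ with $s_i\neq0$, where the $v_i$ are orthonormal and each has a single degree. Put $u_i=\Phi_gv_i$ and $w_i=\lambda^{-1/2}du_i$. For $x,y\in U$ we define
\begin{align}
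C(x)&:=\sum_is_i\big(u_i(x)\otimes u_i(x)-w_i(x)\otimes w_i(x)\big)\, ,\label{Cdef}\\
K(x,y)&:=\sum_{\deg u_i=p}s_i\,u_i(x)\otimes u_i(y)\, .\label{Kdef}
\end{align}
Both are linear in $S$, so they are well defined and smooth on $\mathcal{X}_p$. At points of $Z_p$, all $u_i$ lie in $E^\flat(g,\lambda)$. We regard $K$ as a matrix by means of the coordinate frame. For $\nu\geq1$, let $Y_\nu\subset Z_p$ be the set where all partial derivatives of $K$ of order less than $\nu$ vanish on the diagonal of $U\times U$.

\subsection{The kernel on the diagonal}
We shall express $C$ in the orthonormal frame given by the isometry $\theta_g=(g^{ab})^{1/2}:T_x^*M\to\R^n$. Then $C(x)$ belongs to the space $\mathcal{S}$ of symmetric degree preserving endomorphisms of $\Lambda\R^n$. Define subspaces of $\mathcal{S}$ by
\begin{align*}
\K_0&:=\{C\in\mathcal{S}\,|\,\tr(\eps_\eta C)=0\mbox{ for all }\eta\}\, ,\\
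\K_{j+1}&:=\{C\in\K_j\,|\,\eps_\xi\eps_\eta C+C\eps_\eta\eps_\xi\in\K_j\mbox{ for all }\xi,\eta\}\, .
\end{align*}
They are invariant under conjugation by $O(n)$. The sequence decreases, so it stabilizes at a subspace $\K$, which is preserved by all maps $C\mapsto\eps_\xi\eps_\eta C+C\eps_\eta\eps_\xi$. The next lemma says that outside the middle degree, the elements of $\K$ are accounted for by the Hodge star.

\begin{lemma}\label{algebra}
If $C\in\K$ and $p<n/2$, then $C_p={*}^{-1}C_{n-p}\,{*}$, where $C_q$ is the restriction of $C$ to $\Lambda^q\R^n$.
\end{lemma}
\begin{proof}
Choose an orthonormal basis $e_1,\ldots,e_n$ and abbreviate $\eps_a=\eps_{e_a}$. For $I\subset\{1,\ldots,n\}$ we have $\eps_ae_I=\eps_a(I)e_I$, where the sign vector $\eps(I)\in\{\pm1\}^n$ is negative exactly on $I$. The maps $C\mapsto\eps_a\eps_bC+C\eps_b\eps_a$ preserve $\K$. They are diagonal in the basis
$$B_{II'}=e_I\otimes e_{I'}+e_{I'}\otimes e_I\quad(|I|=|I'|)$$
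of $\mathcal{S}$, which is indexed by unordered pairs. Their eigenvalues on $B_{II'}$ are the entries of the matrix $\eps(I)\eps(I)^T+\eps(I')\eps(I')^T$.

The only sign vectors in the image of this matrix are $\pm\eps(I)$ and $\pm\eps(I')$. This is clear if these vectors are proportional. Otherwise, $\alpha\eps(I)+\beta\eps(I')$ can only be a sign vector if $|\alpha+\beta|=|\alpha-\beta|=1$, which forces $\alpha\beta=0$. It follows that for $|I|=|I'|=p\neq n/2$, the joint eigenspace containing $B_{II'}$ is spanned by $B_{II'}$ and $B_{I^cI'^c}$. The component $C^{II'}$ of $C\in\K$ in this joint eigenspace again lies in $\K$.

Put $\varphi(C)=C_p-{*}^{-1}C_{n-p}\,{*}$. Then $\varphi(C^{II'})=c_{II'}B_{II'}$ for some number $c_{II'}$, and $\varphi(C)=\sum c_{II'}B_{II'}$. Because $\K\subset\K_0$ and $\eps(I^c)=-\eps(I)$,
$$0=\tr(\eps_1C^{II})=2\eps_1(I)\,c_{II}\, .$$
So the diagonal entries of $\varphi(C)$ vanish. The basis was arbitrary, hence for every $C\in\K$ the quadratic form of $\varphi(C)$ vanishes on all decomposable $p$-vectors $\omega$. Applied to $C^{II'}$, this says that $c_{II'}\,\omega_I\omega_{I'}=0$. There is a decomposable $\omega$ all of whose Pl\"ucker coordinates $\omega_I$ are nonzero. We conclude that all $c_{II'}$ vanish.
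\end{proof}

\begin{proposition}\label{stepone}
The set $Z_p\setminus Y_1$ is thin.
\end{proposition}
\begin{proof}
Let $Z^j\subset Z_p$ be the set where $C(x)\in\K_j$ for all $x\in U$. At a point of $Z_p$, Lemma \ref{variation} gives
$$0=\tr(S\dot r)=-\lambda\int_M\tr(\hat hC)$$
for every invariant $h$, where (\ref{Cdef}) is read on all of $M$. This tensor is $G$-invariant because $S$ commutes with $G$. Taking for $h$ the invariant extension of any field with compact support in $U$, we find that $Z^0=Z_p$.

Consider the map $\Theta_j=C\bmod\K_j$, which vanishes on $Z^j$. Suppose that its derivative has finite rank at a point of $Z^j$. We claim that this point lies in $Z^{j+1}$.

We vary $g$ and keep $\lambda$ and $S$ fixed. The frame varies by $\dot\theta\theta^{-1}=-h+L$, where $L$ is skew and depends pointwise linearly on $h$. On forms this induces $\frac12\hat h-\frac12\tr h+L^\wedge$. Now use the variation $e^{i\tau\xi(x)}h$. By (\ref{udot}) and Lemma \ref{wkb}, the variation of the frame components of $u_i$ and $w_i$ is obtained by applying
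$$e^{i\tau\xi(x)}\big(-A_0+\tfrac12\hat h-\tfrac12\tr h+L^\wedge\big)=e^{i\tau\xi(x)}\big(\tfrac12\eps_\xi\hat h-\tfrac12\tr h+L^\wedge\big)\, ,$$
up to $\mathcal{O}(\tau^{-1})$ and modulo a fixed finite dimensional space. With the same proviso,
$$\dot C=e^{i\tau\xi(x)}\Big(\tfrac12\big(\eps_\xi\hat hC+C\hat h\eps_\xi\big)-(\tr h)C+[L^\wedge,C]\Big)\, .$$
The last two terms lie in $\K_j$, since this subspace is $O(n)$-invariant. Lemma \ref{finiterank} shows that $\eps_\xi\hat hC+C\hat h\eps_\xi\in\K_j$ everywhere on $U$. At a given $x$, the covector $\xi$ is arbitrary and we may take $\hat h=\eps_\eta$. This proves the claim. By Lemma \ref{thin}, each $Z^j\setminus Z^{j+1}$ is thin.

It remains to see that $\bigcap_jZ^j\subset Y_1$. No $w_i$ has degree $p$, because $S$ vanishes in degrees below $p$. So $C_p(x)$ is $K(x,x)$, written in the orthonormal frame. If $2p<n-1$, then $n-p>m+1$ and hence $C_{n-p}=0$. If $2p=n-1$, then ${*}w_i=Ju_i$, and since $S$ commutes with the orthogonal map $J$,
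$${*}^{-1}C_{n-p}\,{*}=-\sum_is_i\,Ju_i\otimes Ju_i=-C_p\, .$$
In both cases Lemma \ref{algebra} gives $C_p=0$.
\end{proof}

\begin{example}
The relation in Example \ref{running} corresponds to a constant $C$. Up to a factor, it is diagonal with entries $1,-1,-1,1$ on $1,e_1,e_2,e_1\wedge e_2$ and zero elsewhere. It lies in $\K_0$, but not in $\K_1$, because $\tr(\eps_3\eps_1\eps_2C)=4$. Here a single round of oscillating variations suffices.
\end{example}

\subsection{The kernel near the diagonal}
To treat the derivatives of $K$, we shall continue $\xi$ analytically to a complex null vector. This requires one more algebraic fact.

\begin{lemma}\label{null}
Let $0\neq e\in\C^n$ with $e\cdot e=0$, and put $N=e\wedge\iota_e$. Let $1\leq p<n/2$. If $\omega\in\Lambda^p\C^n$ satisfies $N\hat h\omega=0$ for all symmetric $h$, then $\omega=0$.
\end{lemma}
\begin{proof}
By linearity, $h$ may be complex. For $h={\rm id}$ we have $\hat h=n-2p\neq0$. Thus $N\omega=0$, and so $Nh^\wedge\omega=0$ for all symmetric $h$. Choose a null vector $f$ with $e\cdot f=1$. Let $W$ be the orthogonal complement of $e$ and $f$, and write
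$$\omega=\omega_0+e\wedge\omega_1+f\wedge\omega_2+e\wedge f\wedge\omega_3\ \mbox{ with }\omega_j\in\Lambda W\, .$$
Then $N\omega=e\wedge\omega_2$, so $\omega_2=0$. For $h=f\otimes f$ we get $Nh^\wedge\omega=e\wedge\omega_1$, so $\omega_1=0$. For $h=f\otimes\eta+\eta\otimes f$ with $\eta\in W$, we get $\iota_\eta\omega_0=\eta\wedge\omega_3$. Wedging this with $\eta$ and summing over an orthonormal basis of $W$ gives $p\,\omega_0=0$. Contracting with $\eta$ instead gives $(n-p)\omega_3=0$.
\end{proof}

\begin{proposition}\label{steptwo}
For every $\nu\geq1$, the set $Y_\nu\setminus Y_{\nu+1}$ is thin.
\end{proposition}
\begin{proof}
Let $\Theta$ consist of the derivatives of $K$ of order less than $\nu$, restricted to the diagonal. Suppose that the derivative of $\Theta$ has finite rank at a point of $Y_\nu$. By Lemma \ref{thin}, it suffices to show that this point lies in $Y_{\nu+1}$.

The derivatives of order $\nu-1$ vanish along the whole diagonal. Hence the Taylor term of degree $\nu$ of $K$ at a diagonal point has the form $P(x-y)$, where $P(z)$ is a homogeneous matrix polynomial depending on that point. We have to prove that $P=0$. From $K(y,x)=K(x,y)^T$ we get $P^T=(-1)^\nu P$. Moreover, $K$ solves (\ref{eigen}) in the variable $x$. The terms of lowest order in that equation say that the entries of $P$ are harmonic for the metric frozen at the point.

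Apply the variation $e^{i\tau\xi(x)}h$. By (\ref{udot}) and Lemma \ref{wkb}, modulo a fixed finite dimensional space,
$$-\dot K(x,y)\equiv H(x,y)+H(y,x)^T,\ \mbox{ where }\ H\sim e^{i\tau\xi(x)}\sum_j\tau^{-j}A_jK$$
and $A_j$ acts in the variable $x$. Since $A_j$ has order at most $j$, we find on the diagonal that
\begin{align*}
H&=\tau^{-\nu}e^{i\tau\xi(x)}\big(X+o(1)\big),&X&:=\sigma_\nu(D)P\, ,\\
(\partial_{x_a}-\partial_{y_a})H&=\tau^{1-\nu}e^{i\tau\xi(x)}\big(i\xi_aX+2X_a+o(1)\big),&X_a&:=\partial_{z_a}\sigma_{\nu-1}(D)P\, .
\end{align*}
We multiply by $\tau^\nu$ and $\tau^{\nu-1}$ respectively, and use Lemma \ref{finiterank}. The components of order zero of $\Theta$ give
\begin{align}\label{idzero}
X+X^T=0\, .
\end{align}
If $\nu\geq2$, then the components of order one give in addition
\begin{align}\label{idone}
i\xi_a(X-X^T)+2(X_a-X_a^T)=0\ \mbox{ for }1\leq a\leq n\, .
\end{align}
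From now on we work at one point of $U$, and make the metric Euclidean there by a linear change of coordinates. The identities hold for all real $\xi\neq0$ and all symmetric matrices $h$.

First let $p=0$. Then (\ref{idzero}) says that $X=0$. For $h={\rm id}$, the symbol (\ref{symbol}) on functions is
$$\sigma(\zeta)=\frac{(n-2)\,\xi\cdot\zeta-2\,\zeta\cdot\zeta}{\xi\cdot\xi+2\,\xi\cdot\zeta+\zeta\cdot\zeta}\, .$$
Because $P$ is harmonic, multiples of $\zeta\cdot\zeta$ do not contribute to $X$. Hence
$$X=(n-2)(-2)^{\nu-1}(-i)^\nu\nu!\,|\xi|^{-2\nu}P(\xi)\, ,$$
and $P=0$ since $n\geq3$.

Now let $p\geq1$. By (\ref{symbol}), $(\xi\cdot\xi)^{j+1}\sigma_j(\zeta)$ is a polynomial in $\xi$. At a null vector $\xi=e\neq0$ its value is $(-2e\cdot\zeta)^jN\hat h$, with $N=e\wedge\iota_e$. So the polynomials $(\xi\cdot\xi)^{\nu+1}X$ and $(\xi\cdot\xi)^{\nu+1}X_a$ take the values $(2i)^\nu\nu!\,N\hat hP(e)$ and $0$ there. After multiplication by $(\xi\cdot\xi)^{\nu+1}$, equations (\ref{idzero}) and (\ref{idone}) are polynomial identities, and we may evaluate them at $e$. We conclude that $N\hat hP(e)$ is skew, and that it is also symmetric if $\nu\geq2$.

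If $\nu\geq2$, then $N\hat hP(e)=0$ for all $h$, so $P(e)=0$ by Lemma \ref{null}. The entries of $P$ thus vanish on the null cone and are divisible by $z\cdot z$. A harmonic polynomial with this property is zero.

If $\nu=1$, then $P$ is skew, while $N$ and $\hat h$ are symmetric. Hence $N\hat hP(e)=P(e)\hat hN$ for all $h$. By Lemma \ref{null}, $P(e)$ vanishes on $\ker N$, which contains the images of $e\wedge$ and of $\iota_e$. By transposition, $\iota_eP(e)=0$ and $e\wedge P(e)=0$. As this holds for all null vectors, there are constant matrices $\alpha$ and $\beta$ with
$$z\wedge P(z)=(z\cdot z)\,\alpha\ \mbox{ and }\ \iota_zP(z)=(z\cdot z)\,\beta\, .$$
Then $z\wedge\alpha=0$ for all $z$, so $\alpha=0$ because $p+1<n$. The identity $z\wedge\iota_z+\iota_z\,z\wedge=z\cdot z$ now gives $P(z)=z\wedge\beta$. For $p\geq2$, the relation $\iota_z\beta=0$ implies that $\beta=0$. For $p=1$, the matrix $P(z)$ is skew and has rank at most one. In both cases $P=0$.
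\end{proof}

\begin{corollary}\label{Zthin}
The set $Z_p$ is thin.
\end{corollary}
\begin{proof}
By Propositions \ref{stepone} and \ref{steptwo}, we only need to show that $\bigcap_\nu Y_\nu$ is empty. At a point of this intersection, fix $y\in U$. The columns of $K(\cdot,y)$ are eigenforms on $M$ that vanish to infinite order at $y$. They are zero by Theorem \ref{ucp}. The $u_i$ are linearly independent, so those of degree $p$ vanish at $y$. Thus they vanish on $U$, and hence on $M$. This contradicts $S_p\neq0$.
\end{proof}

\subsection{Transversality}
All ingredients are now in place.

\begin{proof}[Proof of Theorem \ref{main}]
We start with openness. In terms of a reduction, a family fails to be in general position at $(t,\lambda)$ if and only if there is an $S\in\Sym(F)$ of norm one with
$$(r(g_t)-\lambda)S=0,\quad\tr S=0\ \mbox{ and }\ \tr(S\,\partial_{t_j}r(g_t))=0\ \mbox{ for }1\leq j\leq k\, .$$
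Consider a convergent sequence of families, each failing at some point of $T\times[\lambda_-,\lambda_+]$. Along a subsequence these points converge to some $(t,\lambda)$, and $\lambda$ is an eigenvalue of the limit family at $t$. In a reduction centred there, the corresponding $S$ converge along a further subsequence. So the limit family fails as well.

Next we show that the families whose positive eigenvalues are all stable are dense. Countably many sets $\mathcal{U}\times\mathcal{I}$ from Lemma \ref{reduction} cover all pairs of a metric and a positive eigenvalue. For each of them, Corollary \ref{Zthin} covers $Z_p$ by countably many zero sets of submersions $f$ to $\R^\ell$, where we take $\ell>k+1+\dim\Sym(F)$. The domain of each $f$ is in turn covered by countably many sets $\mathcal{D}$ with two properties:
\begin{itemize}
\item[i)] $\mathcal{D}$ is the product of a closed subset of $\M$ and a compact set of pairs $(\lambda,S)$.
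\item[ii)] There is a finite dimensional space $V$ of invariant symmetric tensors such that, on an open neighbourhood $\mathcal{D}'$ of $\mathcal{D}$, the derivative of $f$ in the directions of $V$, $\lambda$ and $S$ is onto.
\end{itemize}
By i), the families for which some $(g_t,\lambda,S)$ lies in $\mathcal{D}\cap f^{-1}(0)$ form a closed set. This set has empty interior. To see this, extend a given family to a slightly larger open ball. By ii), the solutions $(v,t,\lambda,S)$ of
$$f(g_t+v,\lambda,S)=0\ \mbox{ with }v\in V\mbox{ and }(g_t+v,\lambda,S)\in\mathcal{D}'$$
form a manifold of dimension less than $\dim V$. Hence there is no solution for almost every small $v$. Baire's theorem now gives the asserted density.

Finally, take a family whose positive eigenvalues are all stable, again extended to a larger ball. The openness argument also shows that general position is an open condition on the parameter and on $\lambda$. By compactness, there is therefore a finite dimensional space $V$ such that the family $(t,v)\mapsto g_t+v$ is in general position on an open neighbourhood of $T\times\{0\}\times[\lambda_-,\lambda_+]$.

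For $j\geq1$, let $\mathcal{N}_j$ be the set of $(t,v,\lambda)$ in this neighbourhood with $\dim E^\flat=j$. In a reduction centred at one of its points, $\mathcal{N}_j$ is the zero set of the map $r(g_t+v)-\lambda$ to $\Sym(F)$. General position says that this map is a submersion at the point. So $\mathcal{N}_j$ is a manifold, possibly with components of different dimensions. The projection $\mathcal{N}_j\to V$ is a submersion at the point exactly when the derivatives of $r-\lambda$ in $t$ and $\lambda$ already span $\Sym(F)$. By Sard's theorem, there are arbitrarily small $v$ that are regular values of all these projections. For such $v$, the family $t\mapsto g_t+v$ is in general position on $T\times[\lambda_-,\lambda_+]$.
\end{proof}

\begin{corollary}\label{codim}
Along a generic $k$-parameter family of invariant metrics, the eigenspace of every positive eigenvalue satisfies
$$\sum_i\Big(\mu_i+\kappa_i\frac{\mu_i(\mu_i-1)}{2}\Big)-1\leq k\, .$$
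Near an interior parameter value, the eigenvalue persists without splitting on a submanifold whose codimension is the left hand side. In particular, for a generic invariant metric all these eigenspaces are indecomposable representations of $\Sigma$.
\end{corollary}
\begin{proof}
The inequality follows from Theorem \ref{main} and (\ref{count}). The eigenvalue persists without splitting where $r(g_t)$ is scalar, and $t\mapsto r(g_t)$ is transverse to the line of scalars in $\Sym(F)$.
\end{proof}

\section{Manifolds without a prescribed group}\label{seclist}
We now spell out Corollary \ref{codim} for arbitrary metrics on a closed connected manifold of dimension $n\geq3$. Let $a_p$ be the multiplicity of an eigenvalue $\lambda>0$ on coexact $p$-forms. Its multiplicity on all $p$-forms is then $a_p+a_{p-1}$, where $a_{-1}=a_n=0$. For an orientable manifold we take $G$ trivial. In that case $a_p=a_{n-1-p}$, and we abbreviate
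$$c:=\sum_{2p<n-1}\frac{a_p(a_p+1)}{2}\, .$$

\subsubsection*{Orientable manifolds of even dimension}
Here the condition is $c\leq k+1$. For a generic metric, each eigenspace is spanned by $u$, $du$, ${*}du$ and ${*}u$ for a single coexact $p$-form $u$ with $p\leq n/2-1$. These four forms have distinct degrees unless $p=n/2-1$. So the positive spectrum is simple in every degree except $n/2$, where it is exactly double. Along a generic path, eigenvalues belonging to different $p\leq m$ may cross, but eigenvalues belonging to the same $p$ do not.

\subsubsection*{Orientable manifolds of dimension $4j+3$}
Now $J^2=1$ on $E_m$. If $a_\pm$ are the dimensions of its two eigenspaces, then the condition is
$$c+\frac{a_+(a_++1)}{2}+\frac{a_-(a_-+1)}{2}\leq k+1\, .$$
For a generic metric, the positive spectrum is simple in every degree. For $n=3$, the cases $k=0$ and $k=1$ recover the multiplicity results of \cite{EP} and \cite{Kep} for smooth metrics.

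\subsubsection*{Orientable manifolds of dimension $4j+1$}
In this case $J$ is a complex structure on $E_m$, and the condition is
$$c+(a_m/2)^2\leq k+1\, .$$
For a generic metric, the eigenvalues on coexact $2j$-forms and on exact $(2j+1)$-forms are exactly double. All other positive eigenvalues are simple in each degree. For $n=5$ this contains the multiplicity found in \cite{GH}. A collision of two of the double eigenvalues requires three parameters.

\subsubsection*{Nonorientable manifolds}
Let $M$ be the orientation cover and $G=\{1,\gamma\}$ its deck group. Metrics and forms on the quotient are the invariant metrics and forms on $M$. Because $\gamma J=-J\gamma$, the map $J$ identifies the anti-invariant part of $E_p$ with the invariant part of $E_{n-1-p}$. An element of $\Sym(E^\flat)$ therefore amounts to one symmetric endomorphism of the invariant part of $E_p$ for each $0\leq p\leq n-1$. The condition becomes
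$$\sum_{p=0}^{n-1}\frac{a_p(a_p+1)}{2}\leq k+1\, .$$
For a generic metric, the positive spectrum is thus simple in every degree. Each eigenspace of (\ref{eigen}) is spanned by a pair $u$, $du$ and is the indecomposable representation of Remark \ref{nilpotent}. The only degeneracy that remains is the one caused by the noninvertible symmetry $d$.

\subsubsection*{Back to the flat torus}
Under a small generic perturbation of the metric in Example \ref{running}, the eigenspace of dimension $128$ breaks up into $32$ eigenspaces of dimension $4$. Eight of them have their forms in degrees $0,1,3,4$, and twenty-four have them in degrees $1,2,2,3$. The first order relation that we found between degrees $0$ and $1$ does not come from a hidden symmetry, and it forces no coincidence of eigenvalues.

\end{document}
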